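\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand\E{\mathrm E}
\newcommand\Po{\mathrm{Po}}
\newcommand\Var{\mathrm{Var}}
\newcommand\HH{\mathbb H}
\newcommand\cS{\mathcal S}
\newcommand\cT{\mathcal T}
\newcommand\cB{\mathcal B}
\newcommand\cW{\mathcal W}
\newcommand\cL{\mathcal L}
\newcommand\cD{\mathcal D}
\newcommand\bd{\mathbf d}
\newcommand\sk{\mathsf s}
\newcommand\mm{\mathsf m}
\newcommand\zv{z_{\mathrm v}}
\newcommand\ze{z_{\mathrm e}}
\newcommand\eps{\varepsilon}
\newcommand\av[1]{\langle#1\rangle}

\begin{document}
\title{The condensed phase of random hypergraph 2-coloring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
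\noindent
Coja-Oghlan and Zdeborov\'a proved that for large $k$ the random $k$-uniform hypergraph undergoes a condensation transition shortly before it ceases to be 2-colorable: the typical number of 2-colorings drops exponentially below its mean. We solve the model throughout the condensed phase, for all sufficiently large $k$. We determine the exact 2-colorability threshold and, at every smaller density, the exponential growth rate of the number of 2-colorings. Both agree with the one-step replica symmetry breaking prediction. Moreover, at every density strictly between the two thresholds, the relative sizes of the clusters converge to a Poisson--Dirichlet law. The proof is a cavity argument on clusters, in which a coarse first moment bound on overlaps is upgraded to asymptotic independence by a contraction.
\end{abstract}

\section{Introduction and results}

Statistical mechanics offers a detailed picture of the last stretch of densities at which a random constraint satisfaction problem has solutions~\cite{KMRSZ}. In this \emph{condensed phase} a few clusters should contain almost all solutions, and their sizes should follow a Poisson--Dirichlet law. The number of solutions and the threshold for their existence should be given by one-step replica symmetry breaking (`1RSB'). We prove these predictions for hypergraph 2-coloring with large edge size.

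Let $H_k(n,m)$ be the uniformly random $k$-uniform hypergraph on $V=\{1,\dots,n\}$ with $m$ edges. Throughout, $k$ is fixed and $m/n\to r$. A \emph{2-coloring} of $H$ is a vector $\sigma\in\{\pm1\}^V$ that is constant on no edge. We write $\cS(H)$ for the set of 2-colorings and $Z=Z(H)$ for their number, and `w.h.p.' means with probability tending to one as $n\to\infty$.

\smallskip\noindent{\bf\em What was known.}
Coja-Oghlan and Zdeborov\'a~\cite{CZ} proved for large $k$ that
\begin{equation}\label{annealed}
\tfrac1n\ln Z\to\ln2+r\ln(1-2^{1-k})\quad\text{in probability}
\end{equation}
if $r<2^{k-1}\ln2-\ln2$. They also proved that (\ref{annealed}) fails beyond $2^{k-1}\ln2-\ln2+o_k(1)$, at densities where 2-colorings still exist. They conjectured that the 2-colorability threshold is $2^{k-1}\ln2-\frac{\ln2}2-\frac14+o_k(1)$. Zakharov~\cite{Za} recently showed that a limiting threshold exists and is at most the conjectured value. This left an additive gap of about $0.097$, and no formula for $Z$ in the condensed phase.

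\smallskip\noindent{\bf\em The 1RSB functional.}
A \emph{survey} is a probability distribution on $[0,1]\cap\mathbb Q$. It is \emph{symmetric} if it is invariant under $x\mapsto1-x$. Let $\lambda\in[0,1]$, with the convention $0^0=0$. Given surveys $\nu_{ij}$ for $1\le i\le\bd$ and $1\le j\le k-1$, draw independent $x_{ij}\sim\nu_{ij}$, write $\E_x$ for the expectation over these draws, and put
\[
Y_+=\prod_i\Big(1-\prod_jx_{ij}\Big),\qquad Y_-=\prod_i\Big(1-\prod_j(1-x_{ij})\Big),\qquad
\Lambda=\E_x\big[(Y_++Y_-)^\lambda\,\delta_{Y_+/(Y_++Y_-)}\big].
\]
Let $\zv$ be the total mass of $\Lambda$. If the $\nu_{ij}$ are symmetric, then $\zv>0$ and $T=\Lambda/\zv$ is a symmetric survey. Similarly, let
\[
\ze(\nu_1,\dots,\nu_k)=\E_x\Big[\Big(1-\prod_{j\le k}x_j-\prod_{j\le k}(1-x_j)\Big)^\lambda\Big].
\]
Now let $\pi$ be a distribution on symmetric surveys. Take $\bd\sim\Po(kr)$ and draw all surveys independently from $\pi$. Let $\cT\pi=\cT_{r,\lambda}\pi$ be the law of $T$, and let
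\[
\cB(r,\lambda,\pi)=\E\ln\zv-(k-1)r\,\E\ln\ze .
\]
Set $\nu^0=\frac12(\delta_0+\delta_1)$, $r_-=2^{k-1}\ln2-2$ and $J=[r_-,r_-+2]$. We will see that for large $k$ and $r\in J$ the iterates $\cT^t\delta_{\nu^0}$ converge to a fixed point $\pi_{r,\lambda}$. Define
\[
\Phi(r,\lambda)=\cB(r,\lambda,\pi_{r,\lambda}),\qquad F(r)=\inf_{0<\lambda\le1}\frac{\Phi(r,\lambda)}\lambda .
\]
The value $\Phi(r,1)$ is the right side of (\ref{annealed}). At $\lambda=0$ only the numbers $\eta=\nu(1)$ matter, and $T$ reduces to survey propagation: with $A=\prod_i(1-\prod_j\eta_{ij})$ and $B=\prod_i(1-2\prod_j\eta_{ij})$,
\[
\eta\overset{d}=\frac{A-B}{2A-B},\qquad \Phi(r,0)=\E\ln(2A-B)-(k-1)r\,\E\ln(1-2\eta_1\cdots\eta_k).
\]

\smallskip\noindent{\bf\em The threshold and the number of 2-colorings.}
In the following statements $k_0$ is an absolute constant.

\begin{theorem}\label{Tcol}
For $k\ge k_0$ the function $\Phi(\cdot,0)$ has a unique zero $r_{col}$ in $J$. W.h.p.\ $H_k(n,m)$ is 2-colorable if $r<r_{col}$, and w.h.p.\ it is not 2-colorable if $r>r_{col}$. Moreover,
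\[
r_{col}=2^{k-1}\ln2-\frac{\ln2}2-\frac14+O(k^22^{-k}).
\]
\end{theorem}

In particular, the conjecture from~\cite{CZ} holds. The next theorem covers all densities below $r_{col}$ that (\ref{annealed}) leaves out.

\begin{theorem}\label{Tfree}
For $k\ge k_0$ and $r_-\le r<r_{col}$ we have $\frac1n\ln Z\to F(r)$ in probability. There is $r_{cond}<r_{col}$ such that in this range $F(r)=\Phi(r,1)$ for $r\le r_{cond}$ and $F(r)<\Phi(r,1)$ for $r>r_{cond}$.
\end{theorem}

Thus $r_{cond}$ denotes the exact condensation threshold, which is $2^{k-1}\ln2-\ln2+o_k(1)$ by~\cite{CZ}. Attaching independent uniform signs to the vertices of each edge turns our problem into random NAE-$k$-SAT.

\begin{corollary}\label{Cnae}
For $k\ge k_0$ the satisfiability threshold of random NAE-$k$-SAT also equals $r_{col}$.
\end{corollary}

\noindent{\bf\em The geometry of the condensed phase.}
Let $R(\sigma,\tau)=\frac1n\sum_v\sigma_v\tau_v$ be the \emph{overlap}. The \emph{clusters} of a set $S\subset\{\pm1\}^V$ are the components of the graph on $S$ that joins $\sigma$ and $\tau$ when $R(\sigma,\tau)\ge1/2$. For $r\in J$ the clusters of $\cS(H)$ are w.h.p.\ the local clusters of~\cite{CZ} (see Lemma~\ref{Ltame}), and they come in pairs $\pm C$. Let $w_1\ge w_2\ge\cdots$ be the weights $|C\cup-C|/Z$ of these pairs. For $0<\lambda<1$, the Poisson--Dirichlet law $\mathrm{PD}(\lambda)$ is that of the ranked points of a Poisson process of intensity $x^{-1-\lambda}dx$ on $(0,\infty)$, divided by their sum.

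\begin{theorem}\label{TPD}
Let $k\ge k_0$ and $r_{cond}<r<r_{col}$. The infimum defining $F(r)$ is attained at a unique $\lambda\in(0,1)$, and $(w_1,w_2,\dots)$ converges in distribution to $\mathrm{PD}(\lambda)$. The overlap of two independent uniform 2-colorings of $H_k(n,m)$ converges in distribution to
\[
\lambda\delta_0+\frac{1-\lambda}2(\delta_q+\delta_{-q}),\qquad\text{where } q=\E_{\nu\sim\pi_{r,\lambda}}\int(2x-1)^2\,d\nu(x).
\]
\end{theorem}

So for each $\delta>0$, a bounded number of clusters contain a $1-\delta$ fraction of the 2-colorings with probability at least $1-\delta$. By comparison, \cite{CZ} shows that the cluster of a typical 2-coloring has weight $e^{-o(n)}$ along one sequence of densities near $r_{cond}$.

\smallskip\noindent{\bf Discussion.}
We study $Z_\lambda=\sum_C|C|^\lambda$, where $C$ ranges over the clusters. As long as no single cluster contributes much to this sum, a first moment bound shows that two random clusters have small overlap. The key step is that a small overlap must be a vanishing one, because adding a vertex contracts the distance between the true marginals and those predicted by $T$. This determines the increments of $\ln Z_\lambda$. A continuity argument in $r$ and $\lambda$ then carries the formula $\frac1n\ln Z_\lambda\to\Phi(r,\lambda)$ up to the point where it meets the interpolation upper bound. Theorem~\ref{TPD} follows from the tightness of that bound.

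Like~\cite{CZ}, we need $k\ge k_0$, and we do not estimate $k_0$. Some restriction is to be expected: according to the non-rigorous analysis in~\cite{GDSZ}, the 1RSB value of the threshold is not correct for $k=3,4$.

\section{Related work}

The second moment argument of Achlioptas and Moore~\cite{AM} shows that $H_k(n,m)$ is 2-colorable w.h.p.\ for $r<2^{k-1}\ln2-\frac{1+\ln2}2-o_k(1)$. We use this to start the continuity argument. Coja-Oghlan and Panagiotou~\cite{CP} located the NAE-$k$-SAT threshold up to $o_k(1)$. Zakharov~\cite{Za} proved for all $k\ge3$ that both limiting thresholds exist and that the one for 2-coloring is at most the one for NAE-$k$-SAT. A variational formula for $r_{cond}$ is known for all $k\ge3$~\cite{CKM}; see~\cite{Gu} for $k=3,4$. The predictions that we verify come from~\cite{CNRZ,DRZ,KMRSZ,MP}.

The closest rigorous results concern random \emph{regular} NAE-$k$-SAT for large $k$. There Ding, Sly and Sun~\cite{DSS1} found the threshold, and Sly, Sun and Zhang~\cite{SSZ} proved the 1RSB formula for the number of solutions. Nam, Sly and Sohn~\cite{NSS} proved that boundedly many clusters dominate and that the absolute overlap concentrates on two points. These papers compute two moments of cluster counts, and they rely on almost all local neighborhoods being alike. The use of $Z_\lambda$ is taken from physics and from~\cite{SSZ}.

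The random $k$-SAT threshold was determined for large $k$ in~\cite{DSS2}, and recently for all $k$ by Achlioptas and Vorobyev~\cite{AV}. He, Li and Yang~\cite{HLY} found the $k$-SAT condensation threshold for large $k$, the number of solutions below it, and domination by boundedly many clusters in part of the condensed phase. They too upgrade a coarse overlap bound by a recursion, working with the uniform measure and with cancellation from random signs. At positive temperature, the M\'ezard--Parisi formula with arbitrarily many levels is now known for a class of diluted models~\cite{OAI,Pa2}. We know of no earlier proof of the Poisson--Dirichlet law for the clusters of a sparse random constraint satisfaction problem.

We use the interpolation method~\cite{FL,PT}, the Aizenman--Sims--Starr scheme~\cite{ASS} and the pinning lemma~\cite{Mo,CKPZ}. The first moment arguments of Section~\ref{Sprelim} follow~\cite{AC,CZ}, and the recursion in Section~\ref{SUI} is in the spirit of Weitz~\cite{We}. Deriving Ghirlanda--Guerra identities~\cite{GG} from a differentiable free energy is a standard idea for Gaussian spin glasses~\cite{Pa1}. In Section~\ref{SPD}, long paths that are already present in the hypergraph take the place of the Gaussian terms.

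\section{Preliminaries}\label{Sprelim}

From now on $k\ge k_0$, and
\[
u=2^{1-k},\qquad d=kr,\qquad \eps=k^{-7}.
\]
For $r\in J$ we have $du=k\ln2+O(k2^{-k})$. The letters $K$ and $\rho$ stand for bounds of the form $k^{O(1)}$ and $k^{O(1)}2^{-k}$. They depend on $k$ only and may change from line to line. We write $\|\cdot\|$ for the $\ell^1$ norm of a signed measure. If $\mm\ge0$ and $\mm'$ have total masses $z,z'>0$, then
\begin{equation}\label{norm}
\|\mm/z-\mm'/z'\|\le2\|\mm-\mm'\|/z'.
\end{equation}
For i.i.d.\ pairs $(f_i,h_i)$, an independent $\bd\sim\Po(d)$ and $\Sigma=\sum_{i\le\bd}f_i\prod_{j\ne i}h_j$, we have
\begin{equation}\label{po}
\E\prod_{i\le\bd}h_i=e^{d(\E h-1)},\quad \E\Sigma=d\,\E f\cdot e^{d(\E h-1)},\quad
\E\Sigma^2=\big(d\,\E f^2+d^2(\E fh)^2\big)e^{d(\E h^2-1)}.
\end{equation}

Let $\HH(n,r)$ be the hypergraph with $\Po(rn)$ independent uniform edges. Deleting a vertex and its edges from $\HH(n+1,r)$ leaves $\HH(n,r-(k-1)r/n)$, and the deleted vertex has degree $\Po(kr)$. For $H=\HH(n,r)$, an independent uniform edge $e$ and a bounded function $f$, we have~\cite{LP}
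\begin{equation}\label{poinc}
\partial_r\E f(H)=n\,\E[f(H+e)-f(H)],\qquad \Var f(H)\le rn\,\E(f(H+e)-f(H))^2.
\end{equation}
We obtain $H_k(n,m)$ by conditioning $\HH(n,m/n)$ on an event of probability $\Omega(n^{-1/2})$. Hence exponentially small probabilities carry over to $H_k(n,m)$.

For a cluster $C$ let $x_v(C)$ be the fraction of $\sigma\in C$ with $\sigma_v=1$. The vertex $v$ is \emph{frozen} if $x_v(C)\in\{0,1\}$, and \emph{free} otherwise. Call $H$ \emph{tame} if the following conditions hold.
\begin{description}
\item[T1.] In every cluster at least $(1/2-\eps)n$ vertices are frozen to each color.
\item[T2.] If $\sigma\in C$ and $\tau\in C'$ for clusters $C'\ne\pm C$, then $|R(\sigma,\tau)|\le\eps$.
\end{description}

\begin{lemma}\label{Ltame}
If $r_n\to r\in J$, then $\HH(n,r_n)$ is tame with probability $1-e^{-\Omega(n)}$.
\end{lemma}
\begin{proof}
A fixed $\sigma$ is a 2-coloring with probability at most $e^{-run+o(n)}\le2^{-n}\exp(O(2^{-k})n)$. So by Hoeffding's inequality we may assume that all 2-colorings satisfy $|\sum_v\sigma_v|\le\eps_1n$, where $\eps_1=2^{-k/3}$.

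For two such vectors at distance $xn\le n/2$, a random edge is monochromatic under at least one of them with probability at least $u(2-(1-x+\eps_1)^k-(x+\eps_1)^k)-o(1)$. Let $h$ be the binary entropy function. The expected number of such pairs of 2-colorings has exponential rate at most
\[
h(x)-(1-(1-x)^k)\ln2+O(k2^{-k/3}).
\]
This is negative on $[\eps/4,(1-\eps)/2]$. Indeed, for $x\le1/k$ we have $h(x)=O(x\ln k)$ and $1-(1-x)^k\ge kx/2$. For $1/k\le x\le k^{-1/2}$ we have $h(x)=o_k(1)$ and $1-(1-x)^k\ge1/2$. For larger $x$ we have $(1-x)^k\le e^{-\sqrt k}$ and $h(x)\le\ln2-\eps^2/2$. Since $\cS=-\cS$, we may assume that all overlaps satisfy $|R|<\eps$ or $|R|>1-\eps/2$. This gives T2 and shows that clusters have diameter below $\eps n/4$.

Given $\sigma$, call $U\subset V$ \emph{closed} if there is no edge consisting of a vertex $v\in U$ and $k-1$ vertices of color $-\sigma_v$ outside $U$. If $|U|=xn$ with $\eps/4\le x\le\eps/2$, the number of such edges is Poisson with mean at least $kxn/2$, independently of the monochromatic edges. As $O(2^{-k})+h(x)-kx/2<0$, we may assume that no 2-coloring has a closed set of such a size. The set on which $\sigma$ differs from another member of its cluster is closed and has size below $\eps n/4$. Unions of closed sets are closed. Adding these sets one at a time, we see that their union, the set of free vertices, has size below $\eps n/4$. This gives T1.
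\end{proof}

We record two consequences of tameness. First, let $U$ be a set of $o(n)$ additional vertices and $S\subset\cS(H)\times\{\pm1\}^U$. We say that such an $S$ \emph{lies over} $H$. Its clusters are the non-empty sets $S\cap(C\times\{\pm1\}^U)$, where $C$ is a cluster of $H$. Hence
\[
Z_\lambda(S)=\sum_{C'\text{ cluster of }S}|C'|^\lambda
\]
is monotone on sets lying over $H$. We write $Z_\lambda(H)=Z_\lambda(\cS(H))$.

Second, a cluster $C$ consists of all 2-colorings that agree with its frozen colors. Call an edge \emph{open} in $C$ if it does not contain two vertices frozen to opposite colors, and join two free vertices if they share an open edge. Under the uniform distribution on $C$ the resulting \emph{components} are colored independently.

\section{The 1RSB formula}

\subsection{Continuation in the density: proof of Theorems~\ref{Tcol} and~\ref{Tfree}}

The proof rests on three propositions. The first is analytic and is proved in Section~\ref{Sfix}.

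\begin{proposition}\label{Pfix}
For $(r,\lambda)\in J\times[0,1]$ the limit $\pi_{r,\lambda}$ exists and is a fixed point of $\cT$. Under $\pi_{r,\lambda}$ and under each $\cT^t\delta_{\nu^0}$ we have $\E\|\nu-\nu^0\|^2=O(4^{-k})$. The function $\Phi$ is continuous, it is differentiable in $\lambda\in(0,1)$, and $\partial_r\Phi=\E\ln\ze<0$. For $r=2^{k-1}\ln2-c$,
\begin{equation}\label{expand}
2^k\Phi(r,\lambda)=2c-\ln2-1+2^{\lambda-1}+O(k^22^{-k}).
\end{equation}
\end{proposition}

The second is the interpolation bound, proved in Section~\ref{Sint}.

\begin{proposition}\label{Pup}
If $r_n\to r\in J$ and $s>F(r)$, then $Z(\HH(n,r_n))\le e^{sn}$ with probability $1-e^{-\Omega(n)}$.
\end{proposition}

The third is the main step, and we defer its proof to Section~\ref{Scav}. Call $(r,\lambda)$ \emph{solved} if $\frac1n\ln Z_\lambda(\HH(n,r))\to\Phi(r,\lambda)$ in probability.

\begin{proposition}\label{Pcav}
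There is $K_0=K_0(k)$ such that the following holds for $r\in J$ and $0<\lambda\le1$.
\begin{enumerate}
\item If $\theta>\lambda\max\{F(r),0\}$ and $\ln Z_\lambda(\HH(n,r))\ge\theta n$ w.h.p., then $(r,\lambda)$ is solved.
\item If $\ln Z_\lambda(\HH(n,r))\ge3\lambda n$ w.h.p.\ and $r'\in J\cap[r,r+\lambda/K_0]$, then $\ln Z_\lambda(\HH(n,r'))\ge\lambda n$ w.h.p.
\end{enumerate}
\end{proposition}

Since $F(r)\le\Phi(r,1)<1$, the choice $\theta=\lambda$ is always allowed in part~1.

\begin{proof}[Proof of Theorem~\ref{Tcol}]
Proposition~\ref{Pfix} gives the existence, uniqueness and expansion of $r_{col}$. By monotonicity it suffices to treat $\HH(n,r)$ with $r\in J$. If $r>r_{col}$, then $\Phi(r,\lambda)<0$ for small $\lambda$. So $F(r)<0$, and $Z=0$ w.h.p.\ by Proposition~\ref{Pup}.

By~\cite{AM}, $\HH(n,r_-+1)$ is 2-colorable w.h.p. It arises from $\HH(n,r_-)$ by adding $\Po(n)$ edges. By T1, each new edge destroys a given cluster with probability at least $1.5\cdot2^{-k}$, so the cluster survives with probability at most $\exp(-1.5\cdot2^{-k}n)$. Hence $\HH(n,r_-)$ has at least $\exp(2^{-k}n)$ clusters w.h.p. By part~1 of Proposition~\ref{Pcav}, $(r_-,\lambda)$ is solved for $\lambda\le2^{-k}$.

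Now let $r<r_{col}$. For all small enough $\lambda>0$ we have $\Phi(\cdot,\lambda)>3\lambda$ on $[r_-,r]$. Alternating parts~2 and~1, we move from $r_-$ to $r$ in finitely many steps. Thus $(r,\lambda)$ is solved, and $Z>0$ w.h.p.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tfree}]
Let $r_-\le r<r_{col}$. Then $F(r)\ge0$ by Theorem~\ref{Tcol} and Proposition~\ref{Pup}. As $\Phi(r,\lambda)/\lambda\to\infty$ for $\lambda\to0$, locally uniformly in $r$, the function $F$ is continuous and there is a smallest minimizer $\lambda_*\in(0,1]$.

We just saw that $(r,\lambda)$ is solved for small $\lambda$. Suppose that it is solved for some $\lambda<\lambda_*$, and let $g(\lambda)=\Phi(r,\lambda)-\lambda F(r)>0$. Since $Z_\lambda$ increases with $\lambda$ and $F(r)<1$, part~1 of Proposition~\ref{Pcav} shows that $(r,\lambda')$ is solved for $\lambda\le\lambda'\le\min\{1,\lambda+g(\lambda)\}$. As $g$ is continuous and positive on $(0,\lambda_*)$, all pairs with $\lambda<\lambda_*$ are solved.

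If $\lambda_*=1$, then $Z\ge Z_\lambda$ gives $\frac1n\ln Z\ge F(r)-o(1)$ w.h.p. Otherwise $\partial_\lambda\Phi(r,\lambda_*)=F(r)$. By convexity, for $\lambda_1<\lambda_2<\lambda_*$,
\[
\ln Z\ge\ln Z_{\lambda_2}+(1-\lambda_2)\frac{\ln Z_{\lambda_2}-\ln Z_{\lambda_1}}{\lambda_2-\lambda_1}.
\]
Divide by $n$ and let $n\to\infty$, $\lambda_2\uparrow\lambda_*$ and $\lambda_1\uparrow\lambda_*$ in this order. The right side tends to $\lambda_*F(r)+(1-\lambda_*)F(r)=F(r)$. This lower bound passes to $H_k(n,m)$ by monotonicity and the continuity of $F$. Proposition~\ref{Pup} gives the matching upper bound.

Finally, Jensen's inequality gives $\ze\le(1-u)^\lambda$ for symmetric surveys. Hence $\Phi(r,1)-\Phi(r,\lambda)/\lambda$ is non-decreasing in $r$, and so is $\Phi(r,1)-F(r)$. The latter vanishes at $r_-$ by (\ref{annealed}). It is positive near $r_{col}$, because (\ref{expand}) gives $2^k\Phi(r_{col},1)=\frac12+o_k(1)$ and $2^k\cdot2\Phi(r_{col},\frac12)=\sqrt2-1+o_k(1)$.
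\end{proof}

\subsection{Interpolation: proof of Proposition~\ref{Pup} and Corollary~\ref{Cnae}}\label{Sint}

We give the argument of~\cite{FL,PT} in a form that we will need again. Identify a color $s$ with $x=(1+s)/2$, and for $0<b<1$ let
\[
\psi_b(x_1,\dots,x_k)=1-b\prod_jx_j-b\prod_j(1-x_j).
\]
A \emph{soft edge} is a factor $\psi_b(\sigma_{v_1},\dots,\sigma_{v_k})$. A \emph{field} at $v$ is a factor $\psi_b(\sigma_v,x_1,\dots,x_{k-1})$, where $x_j\sim\nu_j$ and the $\nu_j$ are fresh samples from $\pi=\pi_{r,\lambda}$.

\begin{lemma}\label{Lint}
Let $\Psi:\{\pm1\}^V\to(0,\infty)$, $V'\subset V$ and $0<\lambda\le1$. Place $\Po(N)$ soft edges and $\Po(kN)$ fields on independent uniform vertices of $V'$. Then
\[
\E\ln\sum_\sigma\Psi\prod_{\rm edges}\psi_b\le\frac1\lambda\E\ln\E_x\Big(\sum_\sigma\Psi\prod_{\rm fields}\psi_b\Big)^\lambda-\frac{(k-1)N}\lambda\,\E\ln\E_x\psi_b(x_1,\dots,x_k)^\lambda .
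\]
\end{lemma}
\begin{proof}
By continuity with $\pi$ fixed, we may assume $\lambda<1$. Let $(w_\alpha)$ have law $\mathrm{PD}(\lambda)$. For i.i.d.\ $Y_\alpha$ bounded away from $0$ and $\infty$ we have $\E\ln\sum_\alpha w_\alpha Y_\alpha=\frac1\lambda\ln\E Y^\lambda$~\cite{PT}. Draw independent samples $x^\alpha$ from each survey. Let $\varphi(t)=\E\ln\sum_{\alpha,\sigma}w_\alpha\Psi(\sigma)\prod\psi_b$. Here the product comprises $\Po(tN)$ soft edges, $\Po(k(1-t)N)$ fields evaluated at $x^\alpha$, and $\Po((k-1)tN)$ factors $\psi_b(x_1^\alpha,\dots,x_k^\alpha)$ with fresh surveys. The claim is that $\varphi(1)\le\varphi(0)$.

Let $(\alpha_a,\sigma^a)_{a\le l}$ be independent samples from the associated Gibbs measure. For $\tau\in\{\pm1\}^l$ let $f_\tau$ be the fraction of $v\in V'$ with $(\sigma_v^a)_a=\tau$. Let $g_\tau=\E\prod_a\frac12(1+\tau_a(2x^{\alpha_a}-1))$, where the expectation is over a fresh survey and its samples. Differentiating the Poisson means and expanding the logarithms gives
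\[
\varphi'(t)=-N\sum_{l\ge1}\frac{b^l}l\,\E\sum_\tau\big(f_\tau^k-kf_\tau g_\tau^{k-1}+(k-1)g_\tau^k\big),
\]
which is at most zero by the convexity of $x^k$ on $[0,\infty)$.
\end{proof}

Take $\Psi=1$, $V'=V$ and $N=rn$. The right side, divided by $n$, tends to $\Phi(r,\lambda)/\lambda$ as $b\to1$, by dominated convergence. The logarithm on the left is at least $\ln Z$, and it changes by at most $|\ln(1-b)|$ when an edge is added. So edges with repeated vertices and the difference $r_n-r$ are negligible, and Azuma's inequality with a Poisson tail bound yields Proposition~\ref{Pup}.

If the edges carry random signs, $f_\tau$ is replaced by $(f_\tau+f_{-\tau})/2$ in the first term of $\varphi'$. The same replacement does not affect the second term, as $g_\tau=g_{-\tau}$. So the NAE-$k$-SAT threshold is at most $r_{col}$. It is at least $r_{col}$ by Theorem~\ref{Tcol} and \cite[Theorem~1.2]{Za}, which says that it is at least the 2-colorability threshold. This proves Corollary~\ref{Cnae}.\qed

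\section{The recursion: proof of Proposition~\ref{Pfix}}\label{Sfix}

\subsection{Basic estimates}

Given the $k-1$ surveys of an edge, let $\hat\nu$ be the law of the pair $(1-\prod_jx_j,\,1-\prod_j(1-x_j))$. Let $a^+,a^-$ be the $\lambda$-th moments of its two coordinates. Let $\hat\nu^\circ$ be the restriction of $\hat\nu$ to positive pairs, and $g=\|\hat\nu^\circ\|$. For $\bd$ edges put $A_\pm=\prod_ia_i^\pm=\E_xY_\pm^\lambda$. The law of $(Y_+,Y_-)$, restricted to positive pairs, is the multiplicative convolution $\Gamma$ of the $\hat\nu_i^\circ$. Hence
\begin{equation}\label{decomp}
\Lambda=A_+\delta_1+A_-\delta_0+\cL\Gamma,\qquad
\cL\Gamma=\int\Big[(y_++y_-)^\lambda\delta_{y_+/(y_++y_-)}-y_+^\lambda\delta_1-y_-^\lambda\delta_0\Big]d\Gamma .
\end{equation}
The linear map $\cL$ has norm at most $4$. For symmetric surveys we write $a=a^\pm$ and $A=A_\pm$. Since $y^\lambda\ge y$ on $[0,1]$, we then have
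\begin{equation}\label{lower}
a\ge1-u,\qquad \ze\ge1-u,\qquad A\le\zv\le2A .
\end{equation}

Call a random survey \emph{regular} if $\E\|\nu-\nu^0\|^2\le k^{-6}$. Let $(\nu,\nu^*)$ be a pair of regular random surveys. Feed independent copies of this pair into the recursion, with $\bd\sim\Po(d)$, and mark the quantities computed from $\nu^*$ with a star. The pair defining $\hat\nu$ does not depend on $x_j$ if the other $k-2$ arguments include both $0$ and $1$. So if we replace the surveys one at a time, the $j$-th step changes $\hat\nu$ by at most
\[
\|\nu_j-\nu_j^*\|\Big(\prod_{l\ne j}(1-\tilde\nu_l(0))+\prod_{l\ne j}(1-\tilde\nu_l(1))\Big),\qquad\tilde\nu_l\in\{\nu_l,\nu_l^*\}.
\]
Each factor in the products has $L^2$ norm at most $\frac12+k^{-3}$. By independence, for $p=1,2$,
\begin{equation}\label{edge}
\big(\E\|\hat\nu-\hat\nu^*\|^p\big)^{1/p}=O(k2^{-k})\big(\E\|\nu-\nu^*\|^p\big)^{1/p}.
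\end{equation}
Comparison with $\nu^0$ shows that $a^\pm=1-u$ and $g=1-2u$, up to errors of $L^2$ norm $O(k^{-2}2^{-k})$. If $h\ge0$ equals $1-u$ up to such an error, then (\ref{po}) gives
\begin{equation}\label{free}
\E\prod_{i\le\bd}h_i^p=O(2^{-pk})\qquad(p=1,2).
\end{equation}

\subsection{The fixed point}

Let $\mathcal M$ be the set of laws of regular symmetric surveys. It is complete in the $L^1$ Wasserstein metric $\cW$ induced by $\|\cdot\|$. By (\ref{decomp}), $T$ is the normalization of $\delta_0+\delta_1+\cL(\Gamma/A)$, a measure of mass at least one. So (\ref{norm}) and (\ref{free}) with $h=g/a$ give $\E\|T-\nu^0\|^2=O(4^{-k})$. In particular $\cT$ maps $\mathcal M$ to itself. Further,
\[
\|T-T^*\|\le8\sum_i\big\|\hat\nu_i^\circ/a_i-\hat\nu_i^{*\circ}/a_i^*\big\|\prod_{j\ne i}\max\{g_j/a_j,\,g_j^*/a_j^*\}.
\]
By (\ref{po}), (\ref{edge}) and (\ref{free}), $\cT$ contracts $\cW$ by a factor $O(k^22^{-k})\le1/2$. Hence $\pi_{r,\lambda}$ exists.

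For $\pi=\pi_{r,\lambda}$, contraction gives $\cW(\pi_{r',\lambda'},\pi)\le2\cW(\cT_{r',\lambda'}\pi,\cT_{r,\lambda}\pi)$. This tends to zero as $(r',\lambda')\to(r,\lambda)$, by dominated convergence. If $\lambda'=\lambda$, it is $O_k(|r'-r|)$, by coupling the degrees. If $r'=r$ and $\lambda>0$, it is $O_{k,\lambda}(|\lambda'-\lambda|)$, because $|\partial_\lambda y^\lambda|\le2/\lambda$ on $[0,2]$ and $\E(1-u)^{-\bd}<\infty$.

\begin{lemma}\label{Lstat}
For $\pi\in\mathcal M$ we have $|\cB(r,\lambda,\pi)-\Phi(r,\lambda)|=O(k^2)\,\cW(\pi,\pi_{r,\lambda})^2$.
\end{lemma}
\begin{proof}
Couple $\nu\sim\pi$ and $\nu^*\sim\pi_{r,\lambda}$ optimally, and let $w=\E\|\nu-\nu^*\|$. Let $\pi_s\in\mathcal M$ be the law of $\nu^{(s)}=s\nu+(1-s)\nu^*$. By the definitions, one more edge with surveys $\nu_1,\dots,\nu_{k-1}$ multiplies $\zv$ by $\ze(\nu_1,\dots,\nu_{k-1},T)$. Both $\zv$ and $\ze$ are multilinear. So the Mecke formula for the Poisson distribution gives
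\[
\frac{d}{ds}\cB(r,\lambda,\pi_s)=k(k-1)r\,\E[f(\mu')-f(\mu)],\qquad
f(\mu)=\frac{\ze(\nu_1-\nu_1^*,\nu_2^{(s)},\dots,\nu_{k-1}^{(s)},\mu)}{\ze(\nu_1^{(s)},\nu_2^{(s)},\dots,\nu_{k-1}^{(s)},\mu)},
\]
where $\mu'\sim\cT\pi_s$ and $\mu\sim\pi_s$ are independent of $f$. By (\ref{lower}) and the argument for (\ref{edge}), the Lipschitz constant of $f$ on symmetric surveys is $O(\|\nu_1-\nu_1^*\|)\prod_{j=2}^{k-1}(1-\nu_j^{(s)}(0))$. Its mean is $O(2^{-k}w)$. Since $\cW(\cT\pi_s,\pi_s)\le2w$, the derivative is $O(k^2w^2)$.
\end{proof}

Consequently $\Phi(r',\lambda')=\cB(r',\lambda',\pi_{r,\lambda})+O(k^2)\cW(\pi_{r',\lambda'},\pi_{r,\lambda})^2$. So $\Phi$ is continuous, and its partial derivatives are those of $\cB$ with $\pi$ held fixed. At the fixed point, raising $\bd$ by one changes $\E\ln\zv$ by $\E\ln\ze$. Thus $\partial_r\Phi=k\E\ln\ze-(k-1)\E\ln\ze=\E\ln\ze$. This is negative because $\ze\le1-2\prod_j\nu_j(1)$.

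Finally, Lemma~\ref{Lstat} gives $\Phi(r,\lambda)=\cB(r,\lambda,\delta_{\nu^0})+O(k^24^{-k})$. With $Y=(\frac{1-2u}{1-u})^{\bd}$,
\[
\cB(r,\lambda,\delta_{\nu^0})=\ln2+r\ln(1-u)+\E\ln\big(1-(1-2^{\lambda-1})Y\big).
\]
Here $\E Y=2^{-k}+O(k4^{-k})$, $\E Y^2=O(4^{-k})$ and $\ln2+r\ln(1-u)=(2c-\ln2)2^{-k}+O(4^{-k})$. This yields (\ref{expand}) and completes the proof of Proposition~\ref{Pfix}.\qed

\subsection{Asymmetric surveys}

In Section~\ref{Scav} we have to apply the recursion to surveys that are not known to be symmetric. The recursion amplifies a common bias towards one color, but it reverses its sign. Let $\sk(\nu)=\nu(1)-\nu(0)$, and let $\|\cdot\|_\circ$ be the norm of the restriction to $(0,1)$. For symmetric $\nu^*$ we have
\begin{equation}\label{split}
\|\nu-\nu^*\|\le2\|\nu-\nu^*\|_\circ+|\sk(\nu)|.
\end{equation}

\begin{lemma}\label{Lasym}
Let $\nu,\nu^*$ be regular, with $\nu^*$ symmetric. Put $P=\E\|\nu-\nu^*\|_\circ^2$ and $D=P+\E\,\sk(\nu)^2$. There are numbers $\alpha=1+O(1/k)$ and $\beta=O(1/k)$ with the following properties.
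\begin{enumerate}
\item $A_+/A^*$ has mean $\alpha+\beta$ and variance at most $\rho D$.
\item $\E\|\Lambda/A^*-\alpha\Lambda^*/A^*-\beta(\delta_1-\delta_0)\|^2\le\rho D$.
\item $\beta=-c\,\E\sk(\nu)+\beta'$, where $0\le c\le K$ and $\beta'^2\le KP+\rho D$.
\end{enumerate}
\end{lemma}
\begin{proof}
Regularity gives $D=O(k^{-6})$. By (\ref{edge}) and (\ref{split}), $\Delta_\pm=a^\pm/a^*-1$ has $L^2$ norm $O(k2^{-k}\sqrt D)$. By (\ref{po}), $A_\pm/A^*$ has mean $\alpha_\pm=\exp(d\E\Delta_\pm)=1+O(k^2\sqrt D)$ and variance $\alpha_\pm^2(\exp(d\E\Delta_\pm^2)-1)\le\rho D$. Define $\alpha,\beta$ by $\alpha\pm\beta=\alpha_\pm$. This proves part~1.

By (\ref{decomp}), the measure in part~2 equals
\[
(A_+/A^*-\alpha_+)\delta_1+(A_-/A^*-\alpha_-)\delta_0+\cL(\Gamma-\Gamma^*)/A^*+(1-\alpha)\cL\Gamma^*/A^* .
\]
We have $\|\Gamma-\Gamma^*\|/A^*\le2\sum_i\|\hat\nu_i-\hat\nu_i^*\|\prod_{j\ne i}(\max\{g_j,g_j^*\}/a_j^*)$. So by (\ref{po}), (\ref{edge}) and (\ref{free}), the last two terms have second moment $O(k^44^{-k}D)$. This proves part~2.

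By the mean value theorem, $\beta=c_1d\,\E[(a^+-a^-)/a^*]$ with $c_1=\frac12+O(1/k)$. Dropping the denominator changes this by $O(k^22^{-k}\sqrt D)$. Let $\bar\nu=\E\nu$, and let $\bar\nu^\dagger$ be its image under $x\mapsto1-x$. Let $\tilde\nu$ be $\bar\nu$ with the atoms at $0$ and $1$ exchanged. All three are regular. With $f(\mu)=\int(1-\prod_jx_j)^\lambda d\mu^{\otimes(k-1)}$ we have
\[
\E[a^+-a^-]=\big(f(\bar\nu)-f(\tilde\nu)\big)+\big(f(\tilde\nu)-f(\bar\nu^\dagger)\big).
\]
As $\|\tilde\nu-\bar\nu^\dagger\|\le2\sqrt P$, the second difference is $O(k2^{-k}\sqrt P)$ by (\ref{edge}). Likewise the first is $O(k2^{-k})|\sk(\bar\nu)|$. It is zero or has the sign of $-\sk(\bar\nu)$, since the integrand of $f$ is non-increasing. This proves part~3.
\end{proof}

\section{The cavity argument: proof of Proposition~\ref{Pcav}}\label{Scav}

\subsection{Outline}

Fix $r\in J$, $\lambda\in(0,1]$ and $\theta>\lambda\max\{F(r),0\}$. A \emph{sequence} consists of densities $r_n\to r$ and levels $\ell_n=\theta n+o(n)$, defined for infinitely many $n$. Along a sequence let
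\[
H=\HH(n,r_n),\qquad X(\cdot)=\max\{\ln Z_\lambda(\cdot),\ell_n\},\qquad\chi=\mathbf 1\{\ln Z_\lambda(H)\ge\ell_n\}.
\]
Fix $\theta'$ strictly between $\lambda\max\{F(r),0\}$ and $\theta$. Call $H$ \emph{good} if it is tame and $Z(H)^\lambda\le e^{\theta'n}$. By Lemma~\ref{Ltame} and Proposition~\ref{Pup}, this fails with probability $e^{-\Omega(n)}$. Since $X=O(n)$, we ignore this event.

For a set $S$ lying over $H$, let $\av\cdot$ be the average over a cluster $C$ of $S$ drawn with probability proportional to $|C|^\lambda$ and a uniform $\sigma\in C$. If $\ln Z_\lambda(S)\ge\theta n-o(n)$, then each cluster has probability $e^{-\Omega(n)}$. Applying T2 to two independent samples then gives
\begin{equation}\label{spread}
\sum_w\av{\sigma_w}^2\le2\eps n .
\end{equation}
This is the only use that we make of the assumption on $\theta$. From it we derive two facts, in Sections~\ref{SUI} and~\ref{SRS}. In both, $e$ is a uniform edge and $v$ is a fixed vertex.

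\begin{proposition}\label{PUI}
There is $K_0=K_0(k)$ such that along every sequence $\E(X(H+e)-X(H))^2$ and $\E(X(H)-X(H-v))^2$ are at most $K_0^2+o(1)$.
\end{proposition}

\begin{proposition}\label{PRS}
Suppose that $\chi=1$ w.h.p.\ along a sequence. Then $Z_\lambda(H+e)/Z_\lambda(H)$ and $Z_\lambda(H)/Z_\lambda(H-v)$ converge in distribution to $\ze$ and $\zv$, with surveys drawn from $\pi_{r,\lambda}$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{Pcav}]
For part~1, decrease $\theta$ slightly, take $\ell_n=\theta n$, and let $r'=r-(k-1)r/n$. By monotonicity, w.h.p.\ the truncation in $X$ is inactive at all densities in $[r',r]$, with a margin $\Omega(n)$. So replacing $\ell_n$ by $\ell_{n+1}$ changes $\E X$ by $o(1)$. The increments of $X$ converge in distribution by Proposition~\ref{PRS} and are uniformly integrable by Proposition~\ref{PUI}. As this holds along all sequences, their means converge uniformly over $[r',r]$. With (\ref{poinc}) we obtain
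\begin{align*}
\E X(\HH(n+1,r))-\E X(\HH(n,r'))&\to\E\ln\zv,\\
\E X(\HH(n,r))-\E X(\HH(n,r'))&\to(k-1)r\,\E\ln\ze .
\end{align*}
Subtracting and summing over $n$ gives $\E X/n\to\Phi(r,\lambda)$. By (\ref{poinc}) and Proposition~\ref{PUI}, $\Var X=O_k(n)$. So $(r,\lambda)$ is solved.

For part~2 take $\ell_n=\lambda n$, which is allowed on all of $J$. By compactness, Proposition~\ref{PUI} holds uniformly on $J$. So (\ref{poinc}) gives $\E X\ge2\lambda n-o(n)$ and $\Var X=O_k(n)$ at the larger density. Thus w.h.p.\ $X>\lambda n$, that is, $\ln Z_\lambda>\lambda n$.
\end{proof}

\subsection{Proof of Proposition~\ref{PUI}}\label{SUI}

Let $U_j=\{1,\dots,j\}$ for $0\le j\le\ln^2n$. To form a \emph{$j$-system} from $H$, retain each edge $e$ that meets $U_j$ with a probability depending only on $e\cap U_j$, and prescribe the colors of some vertices of $U_j$. The probabilities and colors are deterministic. Let $S$ be the set of 2-colorings of the system, and $S^{w,s}=\{\sigma\in S:\sigma_w=s\}$. Define
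\[
\kappa_j=\sup\E\big(X(S)-X(S^{w,s})\big)^2,
\]
where the supremum is over $j$-systems, $w\notin U_j$ and $s=\pm1$. By symmetry we may take $w=v=j+1$. All sets below lie over $H-U_{j+1}$, which we may assume to be good.

Remove the edges at $v$, prescribe $\sigma_v=s$, and put the edges back at independent uniform times in $[0,1]$. The set $S_t$ of 2-colorings at time $t$ comes from a $(j+1)$-system. We have $X(S)\le X(S_0)+\ln2$ and $S_1=S^{v,s}$. Let $Y=X(S_0)-X(S_1)$. Let $p_e$ be the arrival rate of the edge $e$, so that $\sum_ep_e\le k2^k$. Let $c_t(e)$ be the decrease of $X(S_t)$ that adding $e$ would cause. Splitting $Y$ into a martingale and its compensator and using Cauchy--Schwarz, we get
\begin{equation}\label{mart}
\E Y^2\le2(1+k2^k)\int_0^1\sum_ep_e\,\E c_t(e)^2\,dt .
\end{equation}

Edges with three or more vertices in $U_j$ have total rate $O_k((j/n)^3)$, so they contribute $o(1)$. Any other edge has at least $k-3$ vertices outside $U_{j+1}$, and these are uniformly distributed. For such a vertex $w$ let $c_w=X(S_t)-X(S_t^{w,-s})$. Then $c_t(e)\le\min_{w\in e\setminus U_{j+1}}c_w$ and $\E c_w^2\le\kappa_{j+1}$.

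If $X(S_t)=\ell_n$, all $c_w$ vanish. Otherwise $y^\lambda\ge y$ gives $e^{-c_w}\ge\av{\mathbf 1\{\sigma_w=-s\}}$. So by (\ref{spread}), at most $8\eps n$ vertices have $c_w>\ln4$. Hence the average of $\E c_t(e)^2$ over the outside vertices is at most $2+(9\eps)^{k-4}\kappa_{j+1}$. Since $k^24^k(9\eps)^{k-4}=o_k(1)$, (\ref{mart}) yields
\[
\E(Y+\ln2)^2\le O_k(1)+\kappa_{j+1}/2,\qquad\text{and so}\qquad\kappa_j\le O_k(1)+\kappa_{j+1}/2 .
\]
Trivially $\kappa_j=O(n^2)$. Iterating from $j=\lfloor\ln^2n\rfloor$ downwards, we find $\kappa_0,\kappa_1=O_k(1)$.

An edge containing the vertices $1$ and $2$ is bichromatic once we prescribe $\sigma_1=1$ and $\sigma_2=-1$. So the first expectation in the proposition is at most $2\kappa_0+2\kappa_1+o(1)$. For the second, take $j=0$ and note that $-Y\le X(H)-X(H-v)\le\ln2$.\qed

\subsection{Proof of Proposition~\ref{PRS}}\label{SRS}

We compare the true marginals with local predictions. Put $\nu_v^0=\nu^0$. Let $\nu_v^{t+1}(H)$ be the output of $T$ on the surveys $\nu_w^t(H-v)$, where $e$ ranges over the edges at $v$ and $w\in e\setminus\{v\}$. These surveys are symmetric and depend on bounded neighborhoods only. By local convergence to the Poisson hypertree, their empirical law tends to $\cT^t\delta_{\nu^0}$ in probability. In particular it is regular w.h.p.

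Fix $L\ge1$. Call $w$ \emph{large} in $C$ if it is free and its component has more than $L$ vertices. Let
\[
y_w(C)=1\ \text{ if $w$ is large},\qquad y_w(C)=x_w(C)\ \text{ otherwise}.
\]
These numbers lie in a finite set that depends only on $L$. Choose $N$ independent uniform vertices, the \emph{pins}. Partition the clusters into \emph{states} $\gamma$ according to the $y$-values of the pins. Let $\omega_\gamma$ be the probability of $\gamma$ under $\av\cdot$, let $\av\cdot_\gamma$ be the conditional average, and let $\nu_w^\gamma$ be the conditional law of $y_w$. With $w$ a uniform vertex, define
\begin{align*}
P(t,L)&=\sup\limsup_n\E\Big[\chi\sum_\gamma\omega_\gamma\|\nu_w^\gamma-\nu_w^t\|_\circ^2\Big],\\
Q(L)&=\sup\limsup_n\E\Big[\chi\sum_\gamma\omega_\gamma\,\sk(\nu_w^\gamma)^2\Big],\\
\xi(L)&=\sup\limsup_n\E\big[\chi\av{\mathbf 1\{w\text{ is large}\}}\big].
\end{align*}
The suprema are over all $N$ and all sequences. Let $\xi(\infty)$ be the decreasing limit of $\xi(L)$.

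\begin{lemma}\label{Lkey}
With $D=P(t,L)+Q(L)$ we have
\begin{align}
P(t+1,L)&\le\rho D+K\xi(L),\label{k1}\\
Q(L)&\le\rho D+KP(t,L)+K\xi(L),\label{k2}\\
\xi(\infty)&\le\rho D+\rho\,\xi(L).\label{k3}
\end{align}
\end{lemma}

\begin{proof}
Fix $N$ and a sequence. Call its hypergraph $H^+$, and mark the associated quantities with a plus. By symmetry we may evaluate the left sides at a fixed vertex $v$, which w.h.p.\ is not a pin. Let $H=H^+-v$, with the level lowered by one. This is again a sequence, and $\chi^+\le\chi$. The clusters of $H^+$ are the non-empty sets $C^+$ of extensions of the clusters $C$ of $H$. Up to an event of probability $o(1)$, the vertex $v$ has $\bd\sim\Po(d)$ \emph{new edges}, whose other vertices, the \emph{neighbors}, are independent and uniform.

\smallskip\noindent\emph{Step 1: pinning.}
Extend the list of pins to length $N'\ge N$. From now on $\gamma$ denotes a state of $H$ with respect to the longer list. Let $h_n(N')$ be the expectation of $\chi$ times the conditional entropy of $y_w$ given the state. This is bounded and non-increasing in $N'$. For $j$ uniform vertices, consider the relative entropy of the conditional joint law of their $y$-values with respect to the product of its marginals. By the chain rule, its expectation (with the factor $\chi$) is $\sum_{i<j}(h_n(N')-h_n(N'+i))$.

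Pass to a subsequence that attains the upper limit under consideration and along which all $h_n(N')$ converge. We write $o(1)$ for terms that vanish as first $n\to\infty$ and then $N'\to\infty$. By Pinsker's inequality, for each fixed $j$,
\begin{equation}\label{pin}
\E\Big[\chi\sum_\gamma\omega_\gamma\big\|\mathrm{Law}_\gamma(y_{w_1},\dots,y_{w_j})-\nu_{w_1}^\gamma\otimes\dots\otimes\nu_{w_j}^\gamma\big\|\Big]=o(1).
\end{equation}

States with $\omega_\gamma<1/n$ contribute $o(1)$ below, and we discard them. Suppose that $\chi=1$. In a remaining state, let $f_w$ be the probability that $w$ is free. By (\ref{split}), $\|\nu_w^\gamma-\nu^0\|\le|\av{\sigma_w}_\gamma|+4f_w$. By (\ref{spread}) and T1, the mean square of this over $w$ is $O(\eps)\le k^{-6}$.

So given $H$ and the pins, Lemma~\ref{Lasym} applies to the pair $(\nu_w^\gamma,\nu_w^t)$ with $w$ uniform, and the neighbors supply the independent copies. We index the resulting quantities by $\gamma$. The quantities $A^*\ge(1-u)^{\bd}$ and $\Lambda^*$ do not depend on $\gamma$, and $\Lambda^*/\zv^*=\nu_v^{t+1}(H^+)$.

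\smallskip\noindent\emph{Step 2: a single cluster.}
Call a new edge open in $C$ if no two of its neighbors are frozen to opposite colors. Call $C$ \emph{spoiled} if some open new edge contains a large vertex. Say that $C$ has a \emph{collision} if two neighbors, or a neighbor and a pin, lie in one component of size at most $L$. For each $C$ a collision has probability $o(1)$. If $C$ is unspoiled and has no collision, then the independence of the components gives
\begin{equation}\label{exact}
|C^+|=(Y_++Y_-)|C|,\qquad x_v(C^+)=Y_+/(Y_++Y_-),
\end{equation}
with $Y_\pm$ evaluated at the $y$-values of the neighbors. Moreover, only components that meet open new edges are affected. So the pins keep their $y$-values, and at most $kL\bd$ old vertices change theirs.

For $s=\pm$, let $B_s$ indicate that no new edge has all its neighbors frozen to $s$. For every $C$, both $(|C^+|/|C|)^\lambda$ and $(Y_++Y_-)^\lambda$ are at most $B_++B_-$. Let $\xi_C$ be the fraction of large vertices. By T1, a new edge has all its neighbors frozen to $s$ with probability $u(1+O(k\eps))$. It is open and contains a large vertex with probability $O(k2^{-k})\xi_C$. So for the expectation $\E'$ over the new edges, (\ref{po}) gives
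\begin{equation}\label{spoil}
\E'\big[\mathbf 1\{C\text{ spoiled}\}B_s/A^*\big]\le K\xi_C,\qquad
\E'\big[\mathbf 1\{C\text{ spoiled}\}B_+B_-/A^*\big]\le\rho\,\xi_C .
\end{equation}

\smallskip\noindent\emph{Step 3: the new vertex.}
Define
\[
\mm_\gamma=\frac1{A^*}\big\langle(|C^+|/|C|)^\lambda\delta_{x_v(C^+)}\big\rangle_\gamma,\qquad
\zeta=\sum_\gamma\omega_\gamma\|\mm_\gamma\|=\frac{Z_\lambda(H^+)}{A^*Z_\lambda(H)} .
\]
Under $\av\cdot^+$ the event $C\in\gamma$ has probability $\omega_\gamma^+=\omega_\gamma\|\mm_\gamma\|/\zeta$. Given this event, $x_v(C^+)$ has law $\mu_\gamma=\mm_\gamma/\|\mm_\gamma\|$. By (\ref{pin})--(\ref{spoil}) and dominated convergence in $\bd$,
\begin{equation}\label{approx}
\E\Big[\chi\sum_\gamma\omega_\gamma\|\mm_\gamma-\Lambda_\gamma/A^*\|\Big]\le K\xi(L)+o(1).
\end{equation}
Let $\eta$ denote any bound of the form $\rho D+K\xi(L)+o(1)$. Put
\[
e_\gamma=\|\mm_\gamma-\alpha_\gamma\Lambda^*/A^*-\beta_\gamma(\delta_1-\delta_0)\|,\qquad\Xi=\sum_\gamma\omega_\gamma\min\{e_\gamma,e_\gamma^2\}.
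\]
Since $\min\{x+y,(x+y)^2\}=O(x^2+y)$ for $x,y\ge0$, Lemma~\ref{Lasym} and (\ref{approx}) give $\E[\chi\Xi]\le\eta$.

The measure subtracted from $\mm_\gamma$ has mass $\alpha_\gamma\zv^*/A^*\in[0.9,3]$. Suppose that $\Xi\le0.01$. Then $\sum_\gamma\omega_\gamma e_\gamma\le\Xi+\sqrt\Xi\le0.11$, so $\zeta\ge1/2$ and $\omega_\gamma^+\le2\omega_\gamma(3+e_\gamma)$. Let $b_\gamma=\beta_\gamma A^*/(\alpha_\gamma\zv^*)$. By (\ref{norm}), $\|\mu_\gamma-\nu_v^{t+1}-b_\gamma(\delta_1-\delta_0)\|=O(\min\{1,e_\gamma\})$. Therefore
\begin{align}
\sum_\gamma\omega_\gamma^+\|\mu_\gamma-\nu_v^{t+1}-b_\gamma(\delta_1-\delta_0)\|^2&=O(\Xi),\label{new}\\
\sum_\gamma\omega_\gamma^+\min\{1,\beta_\gamma'^2\}&=O\Big(\Xi+\sum_\gamma\omega_\gamma\beta_\gamma'^2\Big).\label{new2}
\end{align}
Both bounds are trivially true if $\Xi>0.01$.

\smallskip\noindent\emph{Step 4: proof of (\ref{k1}).}
Call $C^+$ \emph{exceptional} if $C$ is spoiled or has a collision, or if $v$ is large in $C^+$. We have $\zeta\ge1/2$ unless $\Xi>0.01$. So (\ref{spoil}) and the definition of $\xi(L)$ give
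\begin{equation}\label{exc}
\E\big[\chi^+\av{\mathbf 1\{C^+\text{ exceptional}\}}^+\big]\le\eta .
\end{equation}
For all other clusters the pins keep their values and $y_v(C^+)=x_v(C^+)$.

The sums defining $P(t+1,L)$ and $Q(L)$ average a bounded, convex, Lipschitz function of the conditional law of $y_v$ given the values of the $N$ pins. By (\ref{norm}), such an average is a Lipschitz function of the joint law. By convexity it can only increase when we condition on more pins. So up to an error $\eta$, the two expectations are at most
\[
\E\Big[\chi^+\sum_\gamma\omega_\gamma^+\|\mu_\gamma-\nu_v^{t+1}\|_\circ^2\Big]\qquad\text{and}\qquad\E\Big[\chi^+\sum_\gamma\omega_\gamma^+\sk(\mu_\gamma)^2\Big].
\]
As $\|\delta_1-\delta_0\|_\circ=0$, (\ref{new}) proves (\ref{k1}).

\smallskip\noindent\emph{Step 5: proof of (\ref{k2}).}
Abbreviate $\E^+[f_\gamma]=\E[\chi^+\sum_\gamma\omega_\gamma^+f_\gamma]$. Let $M(C)$ be the average of $\sk(\delta_{y_w(C)})$ over $w$, and $M_\gamma=\av M_\gamma$. By (\ref{new}), (\ref{new2}) and part~3 of Lemma~\ref{Lasym}, which also gives $|\beta'_\gamma|\le K$, we can write
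\begin{equation}\label{sign}
\sk(\mu_\gamma)=-c_\gamma'M_\gamma+\Delta_\gamma,\qquad0\le c'_\gamma\le K,\qquad\E^+[\Delta_\gamma^2]\le\eta+KP(t,L).
\end{equation}
Since the vertices of $H^+$ are exchangeable,
\[
\E\big[\chi^+\av{M(C^+)\,\sk(\delta_{y_v(C^+)})}^+\big]=\E\big[\chi^+\av{M(C^+)^2}^+\big].
\]
By (\ref{exc}), we may replace $y_v(C^+)$ by $x_v(C^+)$ and $M(C^+)$ by $M(C)$ at a cost $\eta$. We may then replace $M(C)$ by $M_\gamma$ at a cost $\eta$. Indeed, (\ref{pin}) with $j=2$ gives $\E[\chi\av{|M-M_\gamma|}]=o(1)$, and $\av\cdot^+$ has density at most $4(1-u)^{-\bd}$ with respect to $\av\cdot$ if $\Xi\le0.01$. Using $c'_\gamma\ge0$, we obtain
\[
\E^+[M_\gamma^2]\le\E^+[M_\gamma\sk(\mu_\gamma)]+\eta\le\E^+[M_\gamma\Delta_\gamma]+\eta\le\tfrac12\E^+[M_\gamma^2]+\tfrac12\E^+[\Delta_\gamma^2]+\eta .
\]
Hence $\E^+[M_\gamma^2]\le\eta+KP(t,L)$. By (\ref{sign}), $\E^+[\sk(\mu_\gamma)^2]$ obeys a bound of the same form. This proves (\ref{k2}).

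\smallskip\noindent\emph{Step 6: proof of (\ref{k3}).}
Here we need a lower bound on $\zeta$ that does not lose $K\xi(L)$. In the absence of a collision we have $|C^+|\ge Y_+|C|$, even if $C$ is spoiled. Indeed, large vertices have $y$-value $1$. So $Y_+$ is the fraction of $\sigma\in C$ for which every new edge has a neighbor that is not large and has color $-1$, and each such $\sigma$ extends by $\sigma_v=1$. By (\ref{pin}), $\zeta\ge\sum_\gamma\omega_\gamma A_{+,\gamma}/A^*$ up to an error of mean $o(1)$. Part~1 of Lemma~\ref{Lasym} and Chebyshev's inequality give
\[
\mathrm P[\chi=1,\ \zeta<1/2]\le\rho D+o(1).
\]
Suppose that $v$ is free in $C^+$ and its component has more than $L'$ vertices. Then $B_+B_-=1$, and either $C$ is spoiled or $kL\bd\ge L'$. By the second bound in (\ref{spoil}),
\[
\xi(L')\le\rho D+\rho\,\xi(L)+4\,\E\big[(1-u)^{-\bd}\mathbf 1\{kL\bd\ge L'\}\big].
\]
Letting $L'\to\infty$ proves (\ref{k3}).
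\end{proof}

Let $P(L)=\limsup_tP(t,L)$, and take upper limits in Lemma~\ref{Lkey}. Substitute (\ref{k1}) into (\ref{k2}). Since $K\rho=o_k(1)$, we get $P(L)+Q(L)\le K\xi(L)$. Then (\ref{k3}) gives $\xi(\infty)\le\rho\,\xi(L)$ for every $L$. Hence $\xi(\infty)=0$, and $P(L)+Q(L)\to0$ as $L\to\infty$.

Now assume that $\chi=1$ w.h.p., and keep the notation of the last proof. By (\ref{approx}), $Z_\lambda(H^+)/Z_\lambda(H)$ differs from $\sum_\gamma\omega_\gamma\|\Lambda_\gamma\|$ by at most $K\xi(L)+o(1)$ in mean. By multilinearity and (\ref{split}), this sum differs from $\zv^*$ by $O_k(\sqrt D)+o(1)$ in mean. Further, $\zv^*$ converges in distribution to $\zv$ with surveys drawn from $\cT^t\delta_{\nu^0}$. Letting $t\to\infty$ and then $L\to\infty$ proves the claim for a vertex.

For an edge $e=\{w_1,\dots,w_k\}$, the surviving fraction of $C$ is $1-\prod_jy_{w_j}-\prod_j(1-y_{w_j})$, unless some $w_j$ is large or two of them lie in one small component. So the same argument applies with $\ze$ in place of $\zv$.\qed

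\section{The weights of the clusters: proof of Theorem~\ref{TPD}}\label{SPD}

\subsection{Outline}

Fix $r\in(r_{cond},r_{col})$ and any minimizer $\lambda$. Then $0<\lambda<1$. Let $\pi=\pi_{r,\lambda}$, and note that $q=1-O(2^{-k})$ by Proposition~\ref{Pfix}. In this section $\av\cdot$ is the average over independent uniform 2-colorings $\sigma^1,\sigma^2,\dots$ of $H_k(n,m)$, and it is zero if there are none. Implied constants may depend on all fixed parameters. Let $R_{ab}=R(\sigma^a,\sigma^b)$. For a polynomial $\phi$ in the overlaps of $\sigma^1,\dots,\sigma^l$, put
\[
\cD_p\phi=\phi\cdot\Big(\sum_{a=1}^lR_{1a}^p-lR_{1,l+1}^p\Big),\qquad c_p=1-(1-\lambda)q^p .
\]
We regard $\cD_p\phi$ as a function of $l+1$ colorings. We will prove the following Ghirlanda--Guerra identities, without perturbing the model.

\begin{proposition}\label{PGG}
For all even $p\ge2$, all $l$ and all $\phi$ we have $\E\av{\cD_p\phi}-c_p\E\av\phi\to0$.
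\end{proposition}

\begin{proof}[Proof of Theorem~\ref{TPD}]
The case $l=1$, $\phi=1$ gives $\E\av{R_{12}^p}\to(1-\lambda)q^p$ for all even $p\ge2$. The odd moments vanish by symmetry. This identifies the limit law of the overlap. Its atom at zero is $\lambda$, so the minimizer is unique.

Write $a\sim b$ if $\sigma^a$ and $\sigma^b$ lie in the same pair $C\cup-C$. By T1 and T2, $R_{ab}^2/q^2-\mathbf 1\{a\sim b\}\to0$ in probability. So the indicator that $\sim$ induces a given partition $\Pi$ of $\{1,\dots,l\}$ is asymptotically a polynomial $\phi$. Suppose that the block of $1$ has size $n_1$. Then the case $p=2$ reads
\[
\mathrm P[\Pi\text{ and }l+1\sim1]=\frac{n_1-\lambda}l\,\mathrm P[\Pi]+o(1).
\]
By symmetry the same holds for every block. Thus the random partition converges to the Chinese restaurant process with parameters $(\lambda,0)$, whose ranked frequencies have law $\mathrm{PD}(\lambda)$. Convergence of exchangeable partitions is equivalent to convergence of their ranked frequencies; see~\cite[Chapters~2 and~3]{Pi} for both facts. Since the limit sums to one, the convergence holds in $\ell^1$.
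\end{proof}

\subsection{Spiders}

A \emph{spider} consists of $p$ paths of $j$ edges each that start at a common center and are otherwise disjoint. Consecutive edges of a path share one vertex, and other edges of the path are disjoint. In the last edge of each path, one vertex of degree one is a \emph{terminal}. All other vertices are \emph{inner}. If two vertices of an edge have colors $s,s'$, the others can be colored in $2^{k-2}-\mathbf 1\{s=s'\}$ ways. Hence the number of 2-colorings of the spider with terminal colors $s_1,\dots,s_p$ is proportional to
\begin{equation}\label{spider}
\psi(s)=\frac12\sum_{s_0=\pm1}\prod_{i=1}^p(1+t_is_0s_i),\qquad\text{where }t_1=\dots=t_p=t=\Big(\frac{-1}{2^{k-1}-1}\Big)^j .
\end{equation}
Write $s_S=\prod_{i\in S}s_i$. For a function $f$ on $\{\pm1\}^p$, let $f[x]$ be its mean when the $s_i$ are independent and equal $1$ with probability $x_i$. For positive $\psi$, and with $x_i\sim\nu_i$ for independent $\nu_i\sim\pi$, define
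\[
c(\psi)=\E\,\frac{\E_x\big[\psi[x]^{\lambda-1}\,(\psi s_{[p]})[x]\big]}{\E_x\,\psi[x]^\lambda}.
\]

Fix a small $\iota=\iota(k)>0$ and a set $I\subset V$ of size $\lfloor\iota n\rfloor$. A \emph{copy} is an embedding of the spider in the hypergraph such that the inner vertices lie in $I$ and belong to no further edges. Let
\[
U(\sigma)=\sum_{\rm copies}\Big(\prod_{v\text{ terminal}}\sigma_v-c(\psi)\Big).
\]
Each vertex is an inner vertex of $O(1)$ copies. So $|U|=O(n)$, and adding an edge changes $U$ by $O(1)$. The expected number of copies is $\Theta(n)$.

\begin{lemma}\label{Lconc}
We have $\E\av{|U|}=o(n)$.
\end{lemma}
\begin{proof}
We first work with $\HH(n,r)$. The function $U$ depends only on the hypergraph $H_I$ of the edges that meet $I$. When we explore $H_I$, a vertex in $I$ has on average at most $kd$ children, of which at most $kd\iota$ lie in $I$. A vertex outside $I$ has on average at most $k^2d\iota$ children. So $H_I$ is subcritical for small $\iota$, and the squares of its component sizes have expected sum $O(n)$.

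Condition on $H_I$ and apply Lemma~\ref{Lint} with $V'=V\setminus I$, $N=(1-\iota)^krn$ and $\Psi=e^{hU}\prod_{e\in H_I}\psi_b$. Let $\varphi(h)$ be the first term on the right, averaged over $H_I$. It is a sum over the components of $H_I$. A component of size $s$ contributes $O(s^2)$ to $\varphi''$. So $\varphi''=O(n)$, uniformly in $h$ and $b$.

To compute $\varphi(0)$ and $\varphi'(0)$, consider $H_I$ with its fields. Reweight the $x$-variables by the $\lambda$-th power of the partition function, and call the resulting law of the marginal of a vertex its survey. On a tree, with $b=1$, these surveys obey the recursion $T$. In this recursion a field acts as an edge whose other vertices have surveys drawn from $\pi$. The components of boundedly many given vertices converge to independent finite branching trees, in which every vertex has a total of $\Po(d)$ child edges and fields. Since $\cT\pi=\pi$, the survey of each root has law $\pi$. To see this, place independent samples of $\pi$ at a fixed depth, use induction, and let the depth tend to infinity.

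In the next two computations, $o(n)$ refers to $n\to\infty$ followed by $b\to1$. The quantities that we average are bounded for fixed $b$. On disjoint finite trees they are continuous in $b\le1$ and uniformly bounded, by symmetry and (\ref{lower}).

Given a copy, the surveys of its terminals in the rest of the system are asymptotically independent with law $\pi$. By the definition of $c(\psi)$, this gives $\varphi'(0)=o(n)$.

Next, retain each edge of $H_I$ with probability $s\in[0,1]$. Add fields so that the expected total number of edges and fields at each vertex remains $d$. The surveys have law $\pi$ for every $s$. So one more edge and one more field each contribute $\lambda^{-1}\E\ln\ze+o(1)$. Edges are added at rate $rn-N$ and fields are removed at $k$ times this rate. At $s=0$ all vertices are isolated, and integration over $s$ gives
\[
\varphi(0)=\frac n\lambda\E\ln\zv-\frac{(k-1)(rn-N)}\lambda\E\ln\ze+o(n).
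\]

Thus the bound from Lemma~\ref{Lint} is at most $n\Phi(r,\lambda)/\lambda+O(h^2n)+o(n)$, and $\Phi(r,\lambda)/\lambda=F(r)$. For fixed $b$ and $h$, the logarithm on its left side changes by $O(1)$ when an edge is added. So it is concentrated, and the bound carries over to $H_k(n,m)$. Hence for fixed $h$, w.h.p.,
\[
\ln\sum_{\sigma\in\cS}e^{hU(\sigma)}\le nF(r)+O(h^2n)+o(n).
\]
By Theorem~\ref{Tfree}, $\av{e^{hU}}\le\exp(O(h^2n)+o(n))$ w.h.p. For any $\delta>0$, Markov's inequality with small $h$ of either sign gives $\av{\mathbf 1\{|U|>\delta n\}}=o(1)$ w.h.p.
\end{proof}

\subsection{Proof of Proposition~\ref{PGG}}

Let $v_1,\dots,v_p$ be independent uniform vertices. Let $\av\cdot_\psi$ be the average in which every $\sigma^a$ is reweighted by $\psi(\sigma^a_{v_1},\dots,\sigma^a_{v_p})$. Treat the $t_i$ in (\ref{spider}) as separate variables near zero, and put
\[
G_n(t_1,\dots,t_p)=\E\av{\phi\,\sigma^1_{v_1}\cdots\sigma^1_{v_p}}_\psi,\qquad c(t_1,\dots,t_p)=c(\psi).
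\]
Suppose that the spider has $n_0$ inner vertices and $m_0$ edges. In $H_k(n+n_0,m+m_0)$, Lemma~\ref{Lconc} gives $\E\av{\phi\,U(\sigma^1)}=o(n)$. By symmetry all potential copies contribute equally to this expectation. Given one of them, deleting its inner vertices leaves $H_k(n,m)$, and the overlaps change by $O(1/n)$. Dividing by the expected number of copies, we obtain for each $t$ in (\ref{spider})
\begin{equation}\label{mecke}
G_n(t,\dots,t)=c(t,\dots,t)\,\E\av\phi_\psi+o(1)=c(t,\dots,t)\big(\E\av\phi+O(|t|)\big)+o(1).
\end{equation}
The constant in $O(|t|)$ does not depend on $j$.

If $t_i=0$, then $\psi$ does not depend on $s_i$, so $c=0$ by the symmetry of $\nu_i$. Taking $p=2$ and $\phi=1$ in (\ref{mecke}) and letting $j\to\infty$, we find $\E\av{(\frac1n\sum_v\sigma_v)^2}\to0$. Averaging over $v_i$, we conclude that $G_n\to0$ whenever some $t_i=0$.

Near the origin, each derivative of $G_n$ is bounded uniformly in $n$. Pass to a subsequence along which $\E\av\phi$ converges and $G_n$ converges, with all derivatives, to a function $G$. Both $G$ and $c$ vanish on the coordinate hyperplanes. So with $\partial=\partial_1\cdots\partial_p$ we have $G(t,\dots,t)=t^p\partial G(0)+O(|t|^{p+1})$, and likewise for $c$. Dividing the limit of (\ref{mecke}) by $t^p$ and letting $j\to\infty$ shows that
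\begin{equation}\label{coef}
\partial G_n(0)-\partial c(0)\,\E\av\phi\to0 .
\end{equation}
As every subsequence contains one of the above kind, (\ref{coef}) holds along the full sequence.

To compute these derivatives we may work modulo $t_1^2,\dots,t_p^2$. Then
\[
\psi\equiv\cosh\Big(\sum_it_is_i\Big)\equiv\exp\Big(\sum_{S\ne\emptyset}J_Ss_S\Big),\qquad J_S=\varkappa_{|S|}\prod_{i\in S}t_i .
\]
Here $\varkappa_i=(\ln\cosh)^{(i)}(0)$, which vanishes for odd $i$ and is non-zero for even $i\ge2$. By the chain rule, at the origin $\partial$ acts as $\sum_\Pi\prod_{S\in\Pi}\varkappa_{|S|}\,\partial/\partial J_S$. The sum is over the partitions $\Pi=\{S_1,\dots,S_g\}$ of $\{1,\dots,p\}$ into even blocks.

Write $\sigma_S^a=\prod_{i\in S}\sigma^a_{v_i}$. Differentiating an average over $l$ colorings in $J_S$ inserts the factor $\sum_{a\le l}\sigma_S^a-l\sigma_S^{l+1}$. Multiplying by $\sigma^1_S$ and averaging over the $v_i$ with $i\in S$ turns this into $\cD_{|S|}$. So the derivative of $G_n$ in $J_{S_1},\dots,J_{S_g}$ is $\E\av{\cD_{|S_g|}\cdots\cD_{|S_1|}\phi}$.

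If only $J_{S_1},\dots,J_{S_g}$ are non-zero, then $c(\psi)$ factorizes over the blocks. With $y=\prod_{i\in S}(2x_i-1)$ and $\tau=\tanh J_S$, the factor of the block $S$ is
\[
\E\,\frac{\E_x[(1+\tau y)^{\lambda-1}(y+\tau)]}{\E_x(1+\tau y)^\lambda}=c_{|S|}J_S+O(J_S^2),
\]
because $\E_xy=0$ and $\E\,\E_xy^2=q^{|S|}$. So (\ref{coef}) becomes
\[
\sum_\Pi\Big(\prod_{S\in\Pi}\varkappa_{|S|}\Big)\Big(\E\av{\cD_{|S_g|}\cdots\cD_{|S_1|}\phi}-c_{|S_g|}\cdots c_{|S_1|}\E\av\phi\Big)\to0 .
\]
We now use induction on $p$, for all $l$ and $\phi$ at once. By the induction hypothesis, each partition with at least two blocks contributes $o(1)$. The remaining term is $\varkappa_p(\E\av{\cD_p\phi}-c_p\E\av\phi)$, and $\varkappa_p\ne0$.\qed

\end{document}
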